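\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Global regularity depends on the metric]{Global regularity in the $\overline{\partial}$-Neumann problem depends on the metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The $\db$-Neumann operator $N_q$ of a smooth bounded pseudoconvex domain is called globally regular if it preserves the forms that are smooth up to the boundary. Compactness of $N_q$ is sufficient for this \cite{KN}, and so is the existence of a defining function that is plurisubharmonic on the boundary \cite{BS91}. On the worm domains of Diederich and Forn\ae ss \cite{DF}, Barrett \cite{Ba} showed that Sobolev estimates fail, and Christ \cite{Ch} showed that global regularity fails. Accounts of the theory are in \cite{BS99, St}.

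The definition of $N_q$ involves a metric. \c{C}elik and Straube \cite{CS} proved that neither compactness nor subellipticity is affected by the choice, as long as the metric is smooth on the closure. They also pointed out that continuity in a fixed Sobolev space is affected, because Kohn's weights \cite{Ko} restore it on the worm domains. Kohn's weight changes with the Sobolev index, however, so this does not decide whether global regularity depends on the metric. We show that it does. In every dimension $n\geq 4$ there is a domain on which all the operators $N_q$ are globally regular in the Euclidean metric, while $N_1$ is not globally regular for certain flat K\"ahler metrics arbitrarily close to the Euclidean one.

These metrics come from applying a M\"obius transformation to one coordinate, and this has two further consequences. First, global regularity of $N_1$ is not invariant under maps that are biholomorphic near the closure. Second, condition R, that is, global regularity of the Bergman projection $P_0$ on functions \cite{BL}, does not imply global regularity of $N_1$. Boas and Straube \cite{BS90} proved that $N_q$ is globally regular if and only if the projections $P_{q-1}$, $P_q$, $P_{q+1}$ onto the $\db$-closed forms are. In $\C^2$, this makes regularity of $N_1$ equivalent to condition R. In our examples $P_0$ is regular and $P_1$ is not. So regularity of the projections, unlike compactness of the $N_q$, does not pass up the $\db$-complex. The opposite situation, in which the projections are regular only at the higher form levels, is treated in \cite{HM}. To our knowledge, all three questions were open.

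Our domains are Hartogs domains over a three dimensional worm; compare \cite{BSa}. The fibers shrink at the boundary of the base in such a way that the Fourier modes which feel the winding change with the boundary distance. Infinitely flat fibers whose shape changes with the scale were recently used by Wang, Yuan, and Zhang \cite{WYZ} to obtain compactness in the presence of an analytic disc. The link between Hartogs domains and magnetic flux is central in \cite{CF}. In the Euclidean metric our modes do not interact. Each one satisfies a compactness estimate outside a few boundary layers, as we show with a variant of the compactness multipliers of \cite{CS}, and this suffices for global regularity. The M\"obius transformation couples the modes. We then prove irregularity by showing that a Toeplitz operator on closed forms has closed range but is not onto. The use of powers of the normal variable and of a scaling limit goes back to Kiselman \cite{Ki} and Barrett \cite{Ba}. The idea of an estimate that holds in a spectral gap is Christ's \cite{Ch}.

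\section{Variation of the Metric}

Let $\Omega$ be a smooth bounded pseudoconvex domain in $\C^n$. For $1\le q\le n$, the operator $N_q$ and the orthogonal projections $P_q$ onto $\ker\db\subset L^2_{(0,q)}(\Omega)$ are related by
\begin{equation}\label{kohn}
P_{q-1}=I-\db^*N_q\db ,\qquad P_q=\db\,\db^*N_q .
\end{equation}
As in \cite{CS}, a metric $G$ assigns to each form level a smooth function on $\overline\Omega$ with values in the positive definite Hermitian matrices. It determines new inner products, and hence operators $N_q^G$ and $P_q^G$. If $F$ is biholomorphic near $\overline\Omega$, pulling back the Euclidean inner products from $F(\Omega)$ gives a metric $G_F$. The pullback $F^*$ intertwines the Euclidean operators on $F(\Omega)$ with $N_q^{G_F}$ and $P_q^{G_F}$.

\begin{theorem}\label{main}
Let $n\geq4$ and $\varepsilon>0$. There are a smooth bounded pseudoconvex domain $\Omega\subset\C^n$ and a map $F$, biholomorphic near $\overline\Omega$, that is a M\"obius transformation in one coordinate and the identity in the others, with the following properties.
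\begin{itemize}
\item[(i)] On $\Omega$, all the operators $N_1,\dots,N_n$ and $P_0,\dots,P_n$ are globally regular.
\item[(ii)] On $F(\Omega)$, there is a smooth compactly supported $(0,1)$-form $f$ with $P_1f\notin W^{\varepsilon}_{(0,1)}(F(\Omega))$.
\end{itemize}
\end{theorem}

The domain is constructed in Section 3. Part (i) is proved in Section 4 and part (ii) in Section 5.

\begin{corollary}
In every dimension $n\geq 4$, global regularity of $N_1$ depends on the metric, is not invariant under maps biholomorphic near the closure, and does not follow from condition R. The first two statements also hold for $N_2$.
\end{corollary}

\begin{proof}
By (ii) and \eqref{kohn}, neither $N_1$ nor $N_2$ is globally regular on $F(\Omega)$. Equivalently, $N_1^{G_F}$ and $N_2^{G_F}$ are not globally regular on $\Omega$. On the other hand, $f\mapsto (\det F')\,f\circ F$ intertwines the Bergman projections on functions, so $F(\Omega)$ inherits condition R from $\Omega$.
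\end{proof}

The next result shows that once irregularity occurs in an analytic family of metrics, it is typical in that family.

\begin{theorem}\label{dichotomy}
Let $\Omega$ be a smooth bounded pseudoconvex domain, and let $G_\lambda$ be metrics that depend real-analytically, in the supremum norm, on $\lambda$ in a compact interval $\mathcal I$. For each $f\in L^2_{(0,q)}(\Omega)$, the set of $\lambda$ for which $P_q^{G_\lambda}f$ is smooth on $\overline\Omega$ either is all of $\mathcal I$ or has measure zero.
\end{theorem}

\begin{proof}
Regard $G_\lambda$ as a multiplication operator on $(0,q)$-forms, so that
\[
f_\lambda:=P_q^{G_\lambda}f=\big(P_qG_\lambda|_{\ker\db}\big)^{-1}P_qG_\lambda f .
\]
This extends to a bounded holomorphic $L^2$-valued function on a bounded convex neighborhood $U\subset\C$ of $\mathcal I$. Each Sobolev norm $\|f_\lambda\|_k$ is lower semicontinuous in $\lambda$. If the set in the theorem has positive measure, it therefore contains a compact set $E$ of positive measure on which $\|f_\lambda\|_k\le C_k$ for all $k$.

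Let $\lambda_0\in \mathcal I\setminus E$, and let $\gamma>0$ be the harmonic measure of $E$ at $\lambda_0$ in $U\setminus E$. Fix $k$, and choose a self-adjoint operator $\Lambda\geq 1$ with domain $W^k$. The function $\log\|1_{[\tau,\infty)}(\Lambda)f_\lambda\|$ is subharmonic. It is bounded above on $U$ independently of $\tau$, and it is at most $\log(C_k'/\tau)$ on $E$. The two constants theorem gives $\|1_{[\tau,\infty)}(\Lambda)f_{\lambda_0}\|\le C_k''\tau^{-\gamma}$. Hence $f_{\lambda_0}\in\Dom\Lambda^{\gamma/2}=W^{k\gamma/2}$. Since $\gamma$ does not depend on $k$, $f_{\lambda_0}$ is smooth on $\overline\Omega$.
\end{proof}

\begin{corollary}
For the domain $\Omega$ of Theorem \ref{main}, there are M\"obius transformations $F_\lambda$ of one coordinate, arbitrarily close to the identity, such that $N_1$ is not globally regular on $F_\lambda(\Omega)$.
\end{corollary}

\begin{proof}
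The map $F$ will be $\eta\mapsto 1/(\eta-c-3)$, where the coordinate $\eta$ satisfies $|\eta|\le c+2$ on $\overline\Omega$. Set
\[
F_\lambda(\eta)=\frac{(1-(c+2)\lambda)^2\,\eta}{1-\lambda\eta},\qquad 0\le\lambda\le\frac1{c+3}.
\]
Then $F_0$ is the identity, and the last map of the family is $-F-1/(c+3)$, which induces the same metric as $F$. By Theorem \ref{dichotomy}, $P_1$ is irregular on $F_\lambda(\Omega)$ for almost every $\lambda$. Now use \eqref{kohn}.
\end{proof}

\emph{Remark 1}: As noted in the introduction, Theorem \ref{main} cannot hold for $n=2$. We do not decide the case $n=3$. Nor do we decide whether continuity in all Sobolev spaces without loss of derivatives depends on the metric; our proof of (i) allows a loss.

\section{A Family of Domains}

We first fix notation. Set $\D_q=\Dom(\db)\cap\Dom(\db^*)\subset L^2_{(0,q)}(\Omega)$ and $Q(v)=\|\db v\|^2+\|\db^*v\|^2$. The forms $d\bar z_I$ are taken to be orthonormal. We write $\|\cdot\|_k$ for Sobolev norms, $\|\cdot\|_E$ for the $L^2$-norm over a set $E$, $\delta$ for the boundary distance, and $\nb v$ for the collection of all $\bar z_j$-derivatives of the coefficients of $v$. The complex Hessian of $\lambda$, viewed as a Hermitian form, is $\Le\lambda$, and
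\[
\Le\lambda(v)=\sideset{}{'}\sum_I\sum_{j,k}\frac{\partial^2\lambda}{\partial z_j\partial\bar z_k}\,v_{jI}\overline{v_{kI}} .
\]
For real $\mu$, let $\iota_\mu$ be the pointwise adjoint of $\db\mu\wedge\cdot\,$. Then $\Le\lambda\geq|\partial\mu|^2$ implies $\Le\lambda(v)\geq|\iota_\mu v|^2$.

On a smooth bounded pseudoconvex domain, the forms in $\D_q$ that are smooth on $\overline\Omega$ are dense in the graph norm, and
\begin{equation}\label{basic}
\|v\|^2\le CQ(v),\qquad \|\nb v\|^2\le Q(v),\qquad \int_\Omega e^b\,\Le b(v)\le Q(v)
\end{equation}
for $v\in\D_q$ and every nonpositive $b\in C^2(\overline\Omega)$ (\cite{BS99}, Section 2). We need the last estimate also for weights that are singular at the boundary.

\begin{lemma}\label{weight}
If $\lambda\in C^2(\Omega)$ is plurisubharmonic and $0\le\lambda\le B$, then $\int_\Omega\Le\lambda(v)\le eB\,Q(v)$ for all $v\in\D_q$.
\end{lemma}

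\begin{proof}
This is the usual exhaustion argument. Write $\Le\lambda(v)=|Av|^2$, with $A\geq0$ a Hermitian matrix function, and let $f=Af_0$ with $f_0\in L^2$ compactly supported. On smooth pseudoconvex domains $\Omega_j\Subset\Omega$ exhausting $\Omega$, the lemma follows from \eqref{basic} with $b=\lambda/B-1$. Hence the orthogonal Hodge decomposition $f=\db\alpha_j+\db^*\beta_j$ on $\Omega_j$ satisfies $\|\alpha_j\|^2+\|\beta_j\|^2\le eB\|f_0\|^2$. For $v\in\D_q$ we have $(f,v)=(\db\alpha_j,v)_{\Omega_j}+(\beta_j,\db v)_{\Omega_j}$. Passing to weak limits gives $(f_0,Av)=(\alpha,\db^*v)+(\beta,\db v)$, with $\|\alpha\|^2+\|\beta\|^2\le eB\|f_0\|^2$.
\end{proof}

We use H\"ormander's theorem \cite{Ho} in the following form. If a bounded pseudoconvex domain carries a function $\lambda$ with $0\le\lambda\le B$ and $\Le\lambda\geq m|\cdot|^2$, then for functions $f$ on it,
\begin{equation}\label{horm}
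\|f-P_0f\|^2\le eBm^{-1}\|\db f\|^2 .
\end{equation}

Now let $r=n-3\geq1$, and use coordinates $(z,w,\eta,\xi)\in\C\times\C^*\times\C^*\times\C^r$. For a parameter $c\geq10$, set
\[
x=c\log\frac{|w|}{c},\qquad y=c\log\frac{|\eta|}{c},\qquad g=x^2+y^2 .
\]
Let $\psi=\exp\big(c^3-c^2/(g-1)\big)$ for $g>1$, and $\psi=0$ for $g\le1$. Define
\[
\varrho=1-|z-e^{icx}|^2-\psi=2\re(ze^{-icx})-|z|^2-\psi,\qquad \mathcal B=\{\varrho>0\}\subset\C^3 .
\]
On $\overline{\mathcal B}$ we have $|z|\le2$ and $g\le1+1/c$, and hence $|\eta|\le c+2$. On $\mathcal B$, put
\[
t=-\log\varrho\geq 0,\qquad s=t+c^{12},\qquad \varphi_0(t,y)=s^{3/4}+s^{1/2}y,\qquad
\varphi=\varphi_0+\frac{g+|z|^2}{c}.
\]
Note that $\varphi\geq\frac12s^{3/4}$. Our domain is
\begin{equation}\label{domain}
\Omega=\{(z,w,\eta,\xi)\;|\;(z,w,\eta)\in\mathcal B,\ h<1\},\qquad h:=|\xi|^2e^{\varphi}.
\end{equation}

\begin{proposition}
The domain $\Omega$ is smooth, bounded, and pseudoconvex.
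\end{proposition}

\begin{proof}
On $b\mathcal B$ we have $\partial\varrho/\partial z\neq0$ unless $z=e^{icx}$, and in that case $d\varrho=-d\psi\ne0$. So $\mathcal B$ is smooth. Let $\tilde x=c\arg w$ be a local conjugate of $x$. Then
\begin{equation}\label{Psi}
\Psi:=-\varrho e^{c\tilde x}=\big|ze^{-ic(x+i\tilde x)/2}\big|^2-2\re\big(ze^{-ic(x+i\tilde x)}\big)+\psi e^{c\tilde x}.
\end{equation}
For $1<g\le2$, the function $\ell(g)=\log\psi$ satisfies $\ell'\geq c^2$ and $|\ell''|\le\frac12\ell'^2$. Since $|\partial\tilde x|=|\partial x|$,
\[
\frac{\Le(\psi e^{c\tilde x})}{\psi e^{c\tilde x}}=2\ell'(|\partial x|^2+|\partial y|^2)+\ell''|\partial g|^2+|\ell'\partial g+c\,\partial\tilde x|^2\geq c^2(|\partial x|^2+|\partial y|^2).
\]
Thus $\Psi$ is plurisubharmonic, and strictly so in $(z,w,\eta)$ where $g>1$. In particular, $\mathcal B$ is pseudoconvex. From $t-c\tilde x=-\log(-\Psi)$ we get
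\[
\Le t\geq|\partial t-c\,\partial\tilde x|^2\geq\tfrac12|\partial t|^2-c^2|\partial x|^2 .
\]
The derivatives of $\varphi_0$ satisfy
\begin{equation}\label{phit}
\tfrac12s^{-1/4}\le\partial_t\varphi_0\le s^{-1/4}\le c^{-3},\qquad|\partial_t^2\varphi_0|\le s^{-5/4},\qquad\partial_t\partial_y\varphi_0=\tfrac12s^{-1/2}.
\end{equation}
Using $s^{-1/2}|\partial t||\partial y|\le\frac1{16}s^{-1/4}|\partial t|^2+4s^{-3/4}|\partial y|^2$, we obtain
\begin{equation}\label{Lphi}
\Le\varphi\geq\tfrac18s^{-1/4}|\partial t|^2+c^{-1}\big(|\partial x|^2+|\partial y|^2+|dz|^2\big).
\end{equation}
Hence the Hartogs domain $\Omega$ is pseudoconvex.

Smoothness is clear except at the points of $b\mathcal B\times\{0\}$. Near such a point, and for $\xi\neq 0$, let $t^*$ solve
\[
\varphi_0(t^*,y)=L:=-\log|\xi|^2-(g+|z|^2)/c .
\]
Then $t^*\sim L^{4/3}$ as $L\to\infty$, and its derivatives in $(L,y)$ grow at most polynomially in $L$. So $e^{-t^*}$ extends smoothly across $\xi=0$ and vanishes there to infinite order. Consequently $e^{-t^*}-\varrho$ is a smooth local defining function for $\Omega$.
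\end{proof}

\section{Multipliers and Global Regularity}

For the moment, let $\Omega$ be any smooth bounded pseudoconvex domain that is invariant under a torus of diagonal unitary maps, and fix $q\geq 1$. A form has \emph{type} $m$, where $m$ is a character of the torus, if pullback by the torus multiplies it by $m$. Forms of different types are orthogonal in $L^2$ and in the unitarily invariant Sobolev norms.

A \emph{layer} is a set $\{\gamma<\log(1/\delta)<100\gamma\}$ with $\gamma\geq0$. Suppose that for each $m$ we are given a union $\Lambda_m$ of at most $n_0$ layers, where $n_0$ is fixed. We call $f\in C(\overline\Omega)$ a \emph{layer multiplier} if for every $\varepsilon>0$ there are a compact set $E\subset\Omega$ and a constant $C_\varepsilon$ such that
\begin{equation}\label{mult}
\|fv\|^2\le\varepsilon Q(v)+C_\varepsilon\|v\|^2_{E\cup\Lambda_m}
\end{equation}
for all $m$ and all $v\in\D_q$ of type $m$. By density, it suffices to check this for smooth $v$.

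\begin{proposition}\label{criterion}
If $1$ is a layer multiplier, then $N_q$ is globally regular.
\end{proposition}

\begin{proof}
\emph{Step 1: regularization.} Near $b\Omega$, let $\Pi$ be the pointwise orthogonal projection onto the forms divisible by $\db\delta$. Let $T_0$ be an invariant real vector field, supported near $b\Omega$, that agrees close to $b\Omega$ with the image of $\nabla\delta$ under the complex structure. It acts on forms coefficientwise. On forms of every degree, set
\[
T=\Pi T_0\Pi+(I-\Pi)T_0(I-\Pi)+\tfrac12\operatorname{div}T_0 .
\]
Then $T-T_0$ has order zero, $T$ is formally skew-adjoint, and $T$ commutes with $\Pi$ and with the torus. Integration along the flow of $T_0$ gives a unitary group $e^{\tau T}$. It grows at most exponentially on each $W^k$, and it preserves
\[
\D^1=\{v\in W^1_{(0,q)}(\Omega)\;|\;\Pi v=0\text{ on }b\Omega\}\subset\D_q .
\]
So for large $a$, the resolvent $R_a=(a+T)^{-1}$ preserves $\D^1$, and it has norm at most $1/a$ on $L^2$ and at most $C/a$ on $W^1$ and $W^2$.

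Let $D$ be the direct sum of $\db$ and its formal adjoint, so that $Q(v)=\|Dv\|^2$. Then
\begin{equation}\label{coerc}
\|v\|_1\le C(\|Tv\|+\|Dv\|),\qquad v\in\D^1 .
\end{equation}
Indeed, \eqref{basic} controls $\nb v$. For a $(1,0)$ field $L$ that is tangent to $b\Omega$, integration by parts gives $\|Lv\|^2\le C(\|\nb v\|^2+\|v\|\,\|v\|_1)$. The only remaining direction is that of $T_0$.

By \eqref{coerc}, the form $Q_\nu(v,v')=(Dv,Dv')+\nu(Tv,Tv')$ is coercive on $\D^1$ for $0<\nu\le1$. Fix $f$ smooth on $\overline\Omega$, and let $u\in\D^1$ solve $Q_\nu(u,\cdot)=(f,\cdot)$ on $\D^1$. By elliptic theory, $u$ is smooth on $\overline\Omega$ (see \cite{KN, FK}). It suffices to bound every $\|u\|_k$ independently of $\nu$, because any limit as $\nu\to0$ equals $N_qf$.

\emph{Step 2: commutators.} Fix a positive integer $p$. In Steps 2 and 3 we assume that $f$, and hence $u$, has type $m$. Constants may depend on $p$, but not on $a$, $m$, or $\nu$.

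If $X$ is a first order operator with smooth coefficients, then so is $X'=[T,X]$, and $XR_a=R_aX+R_aX'R_a$ on $W^1$. For large $a$ this gives
\begin{equation}\label{res}
\|R_aXv\|\le C\|R_av\|_1,\qquad\|DR_av\|\le Ca^{-1}\|Dv\|,\qquad v\in\D^1 .
\end{equation}
For the second inequality, use $\|R_av\|_1\le C(\|v\|+\|DR_av\|)$, which follows from \eqref{coerc}, and absorb the last term.

Put $b=a^2$ and
\[
H=(a+T)R_b=I-(b-a)R_b,\qquad H^{-1}=I+(b-a)R_a,\qquad S=bR_aR_b .
\]
Then $HXH^{-1}=X+(b-a)R_bX'R_a$ and $H^{-1}XH=X-(b-a)R_aX'R_b$. Iterating, with $D^{(j)}$ the $j$-fold commutator of $T$ with $D$, we find
\begin{align*}
H^pDH^{-p}&=\sum_{j=0}^p\binom pj(b-a)^jR_b^j\,D^{(j)}R_a^j,\\
H^{-p}DH^{p}&=\sum_{j=0}^p\binom pj(a-b)^jR_a^j\,D^{(j)}R_b^j .
\end{align*}
The operators $R_a$ and $bR_b$ are uniformly bounded on $L^2$ and $W^1$. By the first part of \eqref{res}, each term with $j\geq1$, applied to $v$, therefore has norm at most $C\|Sv\|_1$. The same holds with $-T$, $H^*$, $S^*$ in place of $T$, $H$, $S$.

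Let $v=H^pu$, and test the equation for $u$ with $H^{*p}v$. This gives
\[
\big(H^pDH^{-p}v,\,(H^*)^{-p}DH^{*p}v\big)+\nu\|Tv\|^2=(H^pf,v).
\]
Since $\|v\|\le C\|Dv\|$, it follows that
\begin{equation}\label{energy}
\|Dv\|\le C\big(\|H^pf\|+\|Sv\|_1+\|S^*v\|_1\big).
\end{equation}

\emph{Step 3: avoiding the layers.} Call $a$ \emph{admissible} for $m$ if $\Lambda_m$ does not meet $\{a^{-5}\le\delta\le a^{-1/2}\}$. Let
\[
v_1=TSv=\frac b{b-a}(bR_b-aR_a)v\in\D^1 .
\]
The spectral theorem gives $\|Sv\|\le\|v\|/a$ and $\|Tv_1\|\le a^2\|v\|$. With \eqref{coerc} and \eqref{res}, we obtain
\[
\|Dv_1\|\le C\|Dv\|,\qquad\|v_1\|_1\le Ca^2\|Dv\|,\qquad\|Sv\|_1\le C\big(\|v_1\|+a^{-1}\|Dv\|\big).
\]
By the trace theorem,
\[
\|v_1\|^2_{\{\delta<a^{-5}\}}\le Ca^{-5}\|v_1\|_1^2\le Ca^{-1}\|Dv\|^2 .
\]
Next, choose $\chi\in C_0^\infty(\Omega)$ with $0\le\chi\le 1$, $\chi=1$ on $\{\delta>a^{-1/2}\}$, and $|\nabla\chi|\le Ca^{1/2}$. For compactly supported forms, $\nb$ controls the full gradient. Therefore
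\[
\|\chi v_1\|^2=-\big(T(\chi^2v_1),Sv\big)\le C\|\chi^2v_1\|_1\,a^{-1}\|v\|\le Ca^{-1/2}\|Dv\|^2 .
\]
If $a$ is large and admissible, these two regions cover $E\cup\Lambda_m$. Applying \eqref{mult}, with multiplier $1$, to $v_1$ yields
\[
\|v_1\|^2\le C\big(\varepsilon+C_\varepsilon a^{-1/2}\big)\|Dv\|^2 .
\]
Taking $\varepsilon$ small and then $a$ large, we can absorb $\|Sv\|_1$ in \eqref{energy}, and likewise $\|S^*v\|_1$. Thus $\|H^pu\|\le C\|H^pf\|$.

At the point $i\lambda$ of the spectrum of $T$, the modulus of $H$ is at most $(1+|\lambda|)/a$, and it is at least $1/2$ if $|\lambda|\geq a^2$. Let $\mathcal E_\tau$ be the spectral projection of $T$ for $\{|\lambda|\geq\tau\}$. We have shown that $\|\mathcal E_{a^2}u\|\le Ca^{-p}\|f\|_p$ for all admissible $a\geq a_p$, where $a_p$ is independent of $m$ and $\nu$.

One layer excludes only values of $\log a$ in an interval $(\gamma/5,200\gamma)$. Hence one of the numbers $\log a=\frac12\,1000^{-j}\log\tau$, $0\le j\le n_0$, is admissible. With $\kappa=\frac12\,1000^{-n_0}$, we conclude that
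\[
\|\mathcal E_\tau u\|\le C_p\,\tau^{-\kappa p}\|f\|_p,\qquad\tau\geq\tau_p .
\]
Summing squares over $m$ extends this to arbitrary smooth $f$. As $p$ is arbitrary, each $\|T^ju\|$ is bounded independently of $\nu$.

\emph{Step 4: the other derivatives.} Let $B(v,v')$ be a sesquilinear form with smooth coefficients, of order at most one in each argument. Since $T_0$ is tangential, $B(Tv,v')+B(v,Tv')$ is again such a form. By induction on $j$,
\[
Q_1(T^ju,v')=(T^jf,v')+(1-\nu)(T^{j+1}u,Tv')+\sum_{i<j}B_{ij}(T^iu,v'),\qquad v'\in\D^1,
\]
with forms $B_{ij}$ of this kind that do not depend on $\nu$. The standard elliptic estimate for the fixed coercive form $Q_1$ gives
\[
\|T^ju\|_{k+1}\le C\Big(\|f\|_{j+k}+\|T^{j+1}u\|_k+\sum_{i<j}\|T^iu\|_{k+1}\Big).
\]
Induction on $k$, and for fixed $k$ on $j$, bounds all $\|T^ju\|_k$ independently of $\nu$.
\end{proof}

The layer multipliers form an ideal in $C(\overline\Omega)$, and it is closed because $\|v\|^2\le CQ(v)$. So, exactly as for compactness multipliers (\cite{CS}, Proposition 1), they are the functions that vanish on their common zero set $A$. Clearly $A\subset b\Omega$. The following lemma is a local form of \cite{CS}, Remark 4.

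\begin{lemma}\label{remove}
Let $\Phi$ be smooth and strictly plurisubharmonic on an open set $U\subset\C^n$. If $\Phi=0$ on $A\cap U$, then $A\cap U=\emptyset$.
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty(U)$. Choose $\chi_0\in C_0^\infty(-1,1)$ equal to $1$ near $0$, and set $\chi_M=\chi\cdot\chi_0(M\Phi)$. Apply \eqref{basic} to $\chi_Mv$, with a function $-4\le b\le0$ that equals $M\Phi-2$ near the support of $\chi_M$. With constants independent of $M$,
\[
M\|\chi_Mv\|^2\le CQ(\chi_Mv)\le C'\big(Q(v)+M^2\|\chi\,\chi_0'(M\Phi)v\|^2\big).
\]
Both $\chi\,\chi_0'(M\Phi)$ and $\chi-\chi_M$ vanish on $A$, so they are layer multipliers. Choosing first $M$, and then the $\varepsilon$ in their estimates, shows that $\chi$ is a layer multiplier.
\end{proof}

We now return to the domain \eqref{domain}, with $c$ fixed. The torus acts by $(\eta,\xi)\mapsto(e^{i\alpha}\eta,e^{i\alpha'}\xi)$, and types are pairs $(k,l)$ of integers. The coefficients of a form of type $m=(k_0,l_0)$ are functions of types $(k,l)$ with $0\le k-k_0\le1$ and $0\le l-l_0\le r$. For each of these with $l\geq0$, put
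\[
\kappa_{kl}=\frac{2k+2}{c(l+r)},
\]
and let $\Lambda_m$ be the union of the layers with $\gamma=\kappa_{kl}^2/9$. Thus $n_0=2(r+1)$.

\begin{proof}[Proof of Theorem \ref{main}, part (i)]
By Proposition \ref{criterion} and \eqref{kohn}, it suffices to show that $A=\emptyset$ for each $q$.

We have $\Le h=h\,\Le\varphi+e^\varphi|d\xi+\xi\,\partial\varphi|^2$. By \eqref{Lphi}, $|\partial\varphi|^2\le Cs\,\Le\varphi$, and $s|\xi|^2\le se^{-\varphi}$ is bounded. So $\Le h$ is at least a fixed multiple of the Euclidean metric on $\{h\geq1/2\}$. Lemma \ref{weight} with $\lambda=h^M$, for an integer $M\geq2$, gives
\begin{equation}\label{outer}
\|v\|^2_{\{h>1-1/M\}}\le CM^{-1}Q(v).
\end{equation}
The sets $\{h\le1-1/M,\ t\le t_1\}$ are compact in $\Omega$. Hence $A\subset b\mathcal B\times\{0\}$.

Next, let $\chi=\chi(x,y)$ be smooth with compact support in $\{g<1\}$ and $0\le\chi\le1$. We claim that $\chi$ is a layer multiplier. Where $g<1$, the function $s$ depends only on $(z,w)$. Fix $(z,w)$, and let all integrals in this paragraph be over the slice $\{(\eta,\xi)\;|\;g<1,\ h<1\}$. Consider the real Euler fields $Z_\eta=\eta\partial_\eta+\bar\eta\partial_{\bar\eta}$ and $Z_\xi=\sum(\xi_j\partial_{\xi_j}+\bar\xi_j\partial_{\bar\xi_j})$, and set
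\[
Z=Z_\eta-\tfrac12(Z_\eta\varphi)Z_\xi,\qquad\text{where }Z_\eta\varphi=cs^{1/2}+2y .
\]
Then $Zh=0$ and $\operatorname{div}Z=2-rZ_\eta\varphi$. A smooth function $f$ of type $(k,l)$ satisfies
\[
Z_\eta f=kf+2\bar\eta f_{\bar\eta},\qquad Z_\xi f=lf+2\sum\bar\xi_jf_{\bar\xi_j}.
\]
Since $s^{1/2}|\xi|$ is bounded, the identity $\int\operatorname{div}(\chi^2|f|^2Z)=0$ yields
\[
\Big|\int\chi^2|f|^2\big[2k+2-(l+r)(cs^{1/2}+2y)\big]\Big|\le C\int\big(|f|^2+|\nb f|^2\big),
\]
with $C$ independent of $k,l,z,w$. If $l\geq0$ and $|s^{1/2}-\kappa_{kl}|\geq\frac12s^{1/2}$, the bracket has constant sign and modulus at least $s^{1/2}$. In that case,
\begin{equation}\label{mode}
\int\chi^2|f|^2\le Cs^{-1/2}\int\big(|f|^2+|\nb f|^2\big).
\end{equation}
If $l<0$, then $f$ is orthogonal to the holomorphic functions on each ball $\{|\xi|^2<e^{-\varphi}\}$, and \eqref{mode} follows from \eqref{horm}. So \eqref{mode} holds unless $l\geq0$ and $\frac49\kappa_{kl}^2<s<4\kappa_{kl}^2$.

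Consider a point with $h\le1-1/M$ and $t\geq t_1$, where $t_1\geq c^{12}$ is large depending on $M$. There $\delta\le C\varrho\le\varrho^{1/2}$. On the ball of radius $\varrho^2$ about this point, $\varphi$ changes by $O(\varrho)$. Since $e^{\varphi/2}\le1/\varrho$, so does $h^{1/2}$, and hence $\delta\geq\varrho^2$. Therefore $s/4\le\log(1/\delta)\le2s$. If the point belongs to an exceptional slice, it lies in the layer with $\gamma=\kappa_{kl}^2/9$.

Apply this to the coefficients of a form $v$ of type $m$, and use \eqref{basic} and \eqref{outer}. The result is
\[
\|\chi v\|^2\le C\big(M^{-1}+t_1^{-1/2}\big)Q(v)+\|v\|^2_{E\cup\Lambda_m},\qquad E=\{h\le1-1/M,\ t\le t_1\}.
\]
This proves the claim. So $A\subset\{\varrho=0,\ \xi=0,\ g\geq1\}$.

Finally we use Lemma \ref{remove} twice, with the local function $\Psi$ of \eqref{Psi}. The choice $\Phi=\Psi+|\xi|^2$ shows that $A$ has no points with $g>1$. The choice $\Phi=\Psi+|\xi|^2+g-1$ then shows that $A=\emptyset$.
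\end{proof}

\section{Obstructions to Global Regularity}

Let $F$ replace $\eta$ by $\zeta=1/(\eta-c-3)$. Write $\Omega_c=F(\Omega)$, with the Euclidean metric of the coordinates $(z,w,\zeta,\xi)$. We will let $c\to\infty$, and in this section \emph{all constants are independent of $c$}. On $\Omega_c$ we have $|\zeta|\le1$ and $|\partial y/\partial\zeta|\geq\frac14|\zeta|^{-2}$. Moreover,
\[
y=c\log\big|1+(3+1/\zeta)/c\big|\longrightarrow y_\infty:=3+\re(1/\zeta)
\]
locally uniformly on $\C^*$. The set
\[
Y=\{(x,\zeta)\in\R\times\C^*\;|\;x^2+y_\infty(\zeta)^2<1\}
\]
is bounded, and its boundary is smooth off $\{\zeta=0\}$. Its Dirichlet Laplacian $-\Delta_Y$ therefore has discrete spectrum; this is what the M\"obius transformation achieves. Let $\mu_1<\mu_2$ be the two smallest distinct eigenvalues. Fix $\beta>0$ with $\mu_1<\beta^2<\mu_2$, and put
\[
\sigma=e^{2i\beta x}.
\]

We begin with the model problem. For $0\le u_*\le\infty$, let
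\[
\M=\{(\omega,\zeta)\in\C^2\;|\;\omega=x+iu,\ u>-u_*,\ (x,\zeta)\in Y\}.
\]
Let $K$ be the space of $\db$-closed forms in $L^2_{(0,1)}(\M)$, and let $P$ be the orthogonal projection onto $K$. We identify $V\,d\bar\omega\wedge d\bar\zeta$ with $V$, so that $\db^*V=V_\zeta\,d\bar\omega-V_\omega\,d\bar\zeta$. For $V\in W_0^1(\M)$ we have $\|\db^*V\|=\frac12\|\nabla V\|$. By Poincar\'e's inequality, $K^\perp=\db^*W_0^1(\M)$.

\begin{lemma}\label{model}
There is $c_0\in(0,1]$, independent of $u_*$, such that $\|P\sigma f\|\geq c_0\|f\|$ for all $f\in K$. If $u_*=0$, there is a nonzero $G\in K$ with $P\bar\sigma G=0$.
\end{lemma}

\begin{proof}
For $V=e^{i\beta x}W$, a computation gives
\begin{equation}\label{conj}
\db\big(e^{-2i\beta x}\,\db^*V\big)=\tfrac14e^{-i\beta x}\mathcal A_\beta W,\qquad \mathcal A_\beta=-(\partial_u-\beta)^2-\Delta_Y .
\end{equation}
Let $f\in K$, and write $\sigma f=f'+\db^*V$ with $f'=P\sigma f$ and $V\in W^1_0(\M)$. Then $\db(\bar\sigma\,\db^*V)=-\db\bar\sigma\wedge f'$, so $\|\mathcal A_\beta W\|\le C\|f'\|$. It suffices to prove $\|W\|_1\le C\|\mathcal A_\beta W\|$.

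Expand $W$ in eigenfunctions of $-\Delta_Y$. A coefficient $W_j(u)$ belonging to an eigenvalue $\mu$ lies in $W_0^1\cap W^2$ on $(-u_*,\infty)$, and $\mathcal A_\beta$ acts on it as $\mu-(\partial_u-\beta)^2$. If $\mu\geq\mu_2$, the required estimate follows, uniformly in $\mu$, from
\[
\re(\mathcal A_\beta W_j,W_j)=\|W_j'\|^2+(\mu-\beta^2)\|W_j\|^2 .
\]
If $\mu=\mu_1$, the operator is $-(\partial_u-a_+)(\partial_u-a_-)$, where $a_\pm=\beta\pm\sqrt{\mu_1}>0$. Every $\phi\in W^1(-u_*,\infty)$ satisfies $\re(\phi',\phi)\le0$, and hence $\|(\partial_u-a_\pm)\phi\|\geq a_\pm\|\phi\|$. Using this twice gives the estimate.

Now let $u_*=0$, and let $\phi_1$ be an eigenfunction for $\mu_1$. Then
\[
W=e^{-\beta u}\sinh(\sqrt{\mu_1}\,u)\,\phi_1
\]
lies in $W_0^1(\M)$, and $\mathcal A_{-\beta}W=0$. By \eqref{conj} with $-\beta$ in place of $\beta$, the nonzero form $G=\sigma\,\db^*(e^{-i\beta x}W)$ is closed. Also $\bar\sigma G\in K^\perp$.
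\end{proof}

We now transfer this lemma to $\Omega_c$. There $\re(ze^{-icx})>0$, so we can write
\[
z=2e^{-cu+i(cx+\theta)},\qquad u>0,\quad|\theta|<\pi/2 .
\]
This defines a holomorphic branch of $\log z$ with bounded imaginary part. The functions $u$ and $\theta$ are pluriharmonic, and $x+iu+\theta/c$ is holomorphic. Consequently
\begin{equation}\label{almost}
\db(x+iu)=-c^{-1}\db\theta .
\end{equation}
Put $\alpha=2\db x=c\,d\bar w/\bar w$, so that $|\alpha|=e^{-x/c}$. For a $(0,2)$-form $v$, let $v^0$ be its coefficient of $\alpha\wedge d\bar\zeta$ in the basis generated by $d\bar z$, $\alpha$, $d\bar\zeta$, $d\bar\xi_j$.

\begin{lemma}\label{two}
Let $v\in\D_2(\Omega_c)$ with $Q(v)\le1$, and let $1\le m\le c$. Then:
\begin{itemize}
\item[(a)] $\|v\|+\|\iota_\theta v\|+\|\nb v^0\|+\|\zeta^{-2}v^0\|\le C$;
\item[(b)] $\|\iota_xv\|^2_{\{g>1-1/m\}\cup\{u<1/m\}}\le C/m$;
\item[(c)] $\|v-v^0\alpha\wedge d\bar\zeta\|_{\{u\geq1/m\}}\to0$ as $c\to\infty$ with $m$ fixed, uniformly in $v$.
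\end{itemize}
\end{lemma}

\begin{proof}
We use Lemma \ref{weight} throughout. For (a), take the weights $|z|^2+x^2+|\zeta|^2+|\xi|^2$, $\theta^2$, and $y^2$, and use $\|\nb v\|\le1$.

For (b), the weight $e^{m(g-1)}\le e$ has Hessian at least $2me^{m(g-1)}|\partial x|^2$, which handles the first set. The weight $e^{-mu}$ gives $\|\iota_uv\|_{\{u<1/m\}}\le C/m$. By \eqref{almost}, $|\iota_xv|\le|\iota_uv|+c^{-1}|\iota_\theta v|$, which handles the second set.

For (c), the weight $|\xi|^2\le e^{-c^9/2}$ disposes of the components containing some $d\bar\xi_j$. Since $\frac i2\,d\bar z/\bar z=\db\theta+c\,\db x$, the components containing $d\bar z$ are bounded by $2|z|(|\iota_\theta v|+c|\iota_xv|)$. Finally, $|z|\le2e^{-c/m}$ on $\{u\geq 1/m\}$.
\end{proof}

From now on, \emph{invariant} means invariant under both rotations $w\mapsto e^{i\gamma}w$ and $\xi\mapsto e^{i\gamma'}\xi$. Let $K_c$ be the space of invariant $\db$-closed forms in $L^2_{(0,1)}(\Omega_c)$. Let $P_c$ be the projection $P_1$ of $\Omega_c$; it maps invariant forms into $K_c$.

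Consider a sequence $c\to\infty$ and numbers $u_c\geq0$ with $u_c\to u_*\in[0,\infty]$. Let $s_c=c^{12}+cu_c$, choose an integer $k$ with $|2k/c-s_c^{1/2}|\le1/c$, and define
\[
\omega=x+i(u-u_c),\qquad\Theta=e^{s_c^{3/4}/2}(\eta/c)^k,\qquad\xi'=\Theta\xi .
\]
Thus $\Theta$ is a zero free holomorphic function of $\zeta$, and $\log|\Theta|^2=\varphi_0(cu_c,y)+O(1/c)$. The functions $(\omega,\zeta,\theta,\xi')$ are coordinates on $\Omega_c$ modulo rotations of $w$. Denote their range by $\widetilde\Omega_c$, and put $\Sigma=\{|\theta|<\pi/2,\ |\xi'|<1\}$. Then $\widetilde\Omega_c$ converges to $\M\times\Sigma$ in the following sense.
\begin{itemize}
\item Each compact subset of $\M\times\Sigma$ lies in $\widetilde\Omega_c$ for large $c$. Indeed, on such a set $\psi=0$ and $\varrho=|z|(2\cos\theta-|z|)$. So $t=cu_c+O(c)$, and $\varphi=\log|\Theta|^2+o(1)$ by \eqref{phit}.
\item Over a compact set of $(\omega,\zeta)\in\C\times\C^*$, the points of $\widetilde\Omega_c$ satisfy $\im\omega>-u_c$, $x^2+y_\infty^2<1+o(1)$, $|\theta|<\pi/2$, and $|\xi'|<1+o(1)$. The last inequality follows from $t\geq cu-\log4$ and \eqref{phit}.
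\end{itemize}

Let $\mathsf m$ be Lebesgue measure in $(\omega,\zeta,\theta,\xi')$, normalized so that the factor $\Sigma$ has measure one. For a suitable constant $\gamma_c>0$, the invariant holomorphic function $\Gamma=\gamma_c\Theta^r/z$ satisfies
\[
\int_{\Omega_c}|f|^2=\int_{\widetilde\Omega_c}|f/\Gamma|^2e^{2x/c}\,d\mathsf m
\]
for all functions $f$ that are invariant under rotations of $w$.

Let $\phi$ be a smooth $(0,1)$- or $(0,2)$-form with compact support in $\C\times\C^*$. Define an invariant form $J\phi$ on $\Omega_c$ by composing the coefficients of $\phi$ with $(\omega,\zeta)$, replacing $d\bar\omega$ by $\alpha$, and multiplying by $\Gamma$. Then $\|J\phi\|\to\|\phi\|_{\M}$. For $(0,1)$-forms, \eqref{almost} gives
\begin{equation}\label{lift}
\db J\phi=J\db\phi+c^{-1}\,\db\theta\wedge J\big((\partial_{\bar\omega}-\partial_\omega)\phi\big).
\end{equation}

We use the customary notions of convergence in varying Hilbert spaces (compare \cite{KS}). A bounded sequence of invariant forms $f_c$ converges \emph{weakly} to a form $f\in L^2(\M)$ if $(f_c,J\phi)\to(f,\phi)_{\M}$ for all $\phi$ as above. It suffices to test with $\phi$ compactly supported in $\M$. The sequence converges \emph{strongly} if also $\|f_c\|\to\|f\|$. Bounded sequences have weakly convergent subsequences, every $f$ is a strong limit, and the inner products of a weakly and a strongly convergent sequence converge. Multiplication by $\sigma$ or $\bar\sigma$ preserves both kinds of convergence. We call $f_c$ \emph{tight} if $\limsup_c\|f_c\|_{\{|u-u_c|>L\}}\to0$ as $L\to\infty$. Strongly convergent sequences are tight.

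\begin{lemma}\label{limit}
Let $f_c$ be invariant $(0,1)$-forms converging weakly to $f$.
\begin{itemize}
\item[(a)] If $f_c\in K_c$, then $f\in K$.
\item[(b)] If $P_cf_c=0$, then $Pf=0$.
\item[(c)] If the convergence is strong, then $P_cf_c\to Pf$ strongly.
\item[(d)] If $f_c\in K_c$ is tight and $f=0$, then $\|(I-P_c)\sigma f_c\|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
We pass to subsequences without comment. The $(0,1)$ vector fields
\begin{gather*}
\bar L_1=\frac{\bar w}c\,\partial_{\bar w}-ic\,\bar z\partial_{\bar z},\qquad
\bar L_2=\partial_{\bar\zeta}-\overline{(\Theta_\zeta/\Theta)}\sum_j\bar\xi_j\partial_{\bar\xi_j},\\
\bar L_3=\bar z\partial_{\bar z},\qquad\bar L_{3+j}=\overline\Theta^{\,-1}\partial_{\bar\xi_j}
\end{gather*}
commute. On functions of $(\omega,\zeta,\theta,\xi')$ they act as $\partial_{\bar\omega}$, $\partial_{\bar\zeta}$, $\frac12(i\partial_\theta-c^{-1}\partial_u)$, and $\partial_{\bar\xi_j'}$, respectively. On compact subsets of $\M\times\Sigma$, both $c|z|$ and $k|\Theta|^{-1}$ tend to zero. So there the Euclidean lengths of $\bar L_1-c^{-1}\bar w\partial_{\bar w}$, of $\bar L_2-\partial_{\bar\zeta}$, and of $\bar L_j$ for $j\geq3$ tend to zero.

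(a) The functions $a_j=f_c(\bar L_j)/\Gamma$ satisfy $\bar L_ia_j=\bar L_ja_i$. They are bounded in $L^2_{\rm loc}(\M\times\Sigma)$, and they tend to zero there for $j\geq3$. The weak limits of $a_1$ and $a_2$ are therefore independent of $\theta$ and holomorphic in $\xi'$. Being invariant under rotations of $\xi'$, they depend only on $(\omega,\zeta)$. The convergence of $\widetilde\Omega_c$ shows that they are the coefficients of $f$. The relation $\bar L_1a_2=\bar L_2a_1$ passes to the limit and gives $\db f=0$.

(b) Write $f_c=\db^*v_c$, where $v_c=\db N_1f_c$ is invariant and $Q(v_c)=\|f_c\|^2$. Let $V$ be a weak limit of $v_c$. By Lemma \ref{two}(a), $\zeta^{-2}V\in L^2(\M)$. By the same lemma and \eqref{lift},
\[
(f,\phi)_{\M}=\lim\,(v_c,\db J\phi)=(V,\db\phi)_{\M}
\]
for all smooth $\phi$ with compact support in $\C\times\C^*$. So after extension by zero, $V_\omega$ and $V_\zeta$ are square integrable on $\C\times\C^*$.

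Choose cutoffs $\chi_j(\zeta)$ that vanish near $0$, equal $1$ for $|\zeta|\geq1/j$, and satisfy $|\nabla\chi_j|\le C/|\zeta|$. By Plancherel's theorem, $\chi_jV$ converges in $W^1(\C^2)$. Each $\chi_jV$ vanishes off $\M$, whose boundary is Lipschitz away from $\zeta=0$, and so lies in $W_0^1(\M)$. Hence $V\in W_0^1(\M)$, and $f=\db^*V\in K^\perp$.

(c) By (a) and (b), every weak limit of $P_cf_c$ equals $Pf$. Also $\|P_cf_c\|^2=(P_cf_c,f_c)\to\|Pf\|^2$.

(d) Write $(I-P_c)\sigma f_c=\db^*v_c$ as in (b), with $Q(v_c)$ bounded. Then
\[
\|(I-P_c)\sigma f_c\|^2=(\db\sigma\wedge f_c,v_c)=2i\beta\,(\sigma f_c,\iota_xv_c).
\]
Use tightness where $|u-u_c|>L$. Use Lemma \ref{two}(b) where $g>1-1/m$ or $u<1/m$, and Lemma \ref{two}(a),(c) on the rest of $\{|\zeta|<1/m\}$. Up to an arbitrarily small error, we may thus restrict the last integral to the part of $\Omega_c$ over a fixed compact set $E\subset\M$. There we may replace $v_c$ by $v_c^0\,\alpha\wedge d\bar\zeta$. Since $\sigma f_c$ tends weakly to zero, it suffices to show that over $E$ the functions $V_c=v_c^0/\Gamma$ converge in $L^2(\widetilde\Omega_c)$ to a function of $(\omega,\zeta)$ alone.

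By Lemma \ref{two}(a), $\bar L_1V_c$ and $\bar L_2V_c$ are bounded in $L^2_{\rm loc}(\M\times\Sigma)$, and $\bar L_jV_c\to0$ there for $j\geq3$. Interior ellipticity in $(\omega,\zeta,\xi')$ bounds all first derivatives in these variables locally. Then $\bar L_3V_c\to0$ gives $\partial_\theta V_c\to0$ locally. By Rellich's lemma, $V_c$ converges in $L^2_{\rm loc}(\M\times\Sigma)$. As in (a), the limit depends only on $(\omega,\zeta)$.

It remains to rule out concentration near the boundary of $\Sigma$. Let $\mathcal S$ be a component of a slice of $\Omega_c$ on which $z$ and $\zeta$ are constant, and suppose it contains a point over $E$. On $\mathcal S$, the function $x+\theta/c$ is constant. So for large $c$, $\mathcal S$ lies over a fixed compact subset of $\M$, and
\[
\mathcal S=\{|\theta|<\arccos(|z|/2),\ |\xi|^2<e^{-\varphi}\}.
\]
This is a pseudoconvex Hartogs domain over an annulus in $w$, and its invariant holomorphic functions are constant. Apply \eqref{horm} on $\mathcal S$ with $\lambda=\theta^2+c^2|\xi|^2$. It shows that $v_c^0$ differs from its mean value by at most $Cc^{-1}\|\nb v_c^0\|_{\mathcal S}$ in $L^2(\mathcal S)$.

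Choose a compact set $\Sigma'\subset\Sigma$ of measure greater than $1-\varepsilon$. For large $c$, the part $\mathcal S'$ of $\mathcal S$ where $(\theta,\xi')\notin\Sigma'$ has relative volume at most $2\varepsilon$. Therefore
\[
\|v_c^0\|^2_{\mathcal S'}\le4\varepsilon\|v_c^0\|^2_{\mathcal S}+Cc^{-2}\|\nb v_c^0\|^2_{\mathcal S}.
\]
Integrating over the slices shows that over $E$, the mass of $V_c$ outside $E\times\Sigma'$ is $O(\varepsilon)+o(1)$. This proves (d).
\end{proof}

\begin{proposition}\label{toeplitz}
There is $c_1>0$ such that, for all large $c$, $\|P_c\sigma f\|\geq c_1\|f\|$ for all $f\in K_c$. On the other hand,
\[
\inf\{\|P_c\bar\sigma G\|\;|\;G\in K_c,\ \|G\|=1\}\to0\quad\text{as }c\to\infty .
\]
\end{proposition}

\begin{proof}
For the second statement, take $u_c=0$ and let $G$ be the form in Lemma \ref{model}. By Lemma \ref{limit}(c), $G$ is a strong limit of forms $G_c\in K_c$, and $P_c\bar\sigma G_c\to P\bar\sigma G=0$ strongly.

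Suppose that the first statement fails. Then along some sequence there are unit vectors $f_c\in K_c$ with $\|P_c\sigma f_c\|\to0$. We first make them tight. The function $\Xi=u-i(x+\theta/c)$ is holomorphic and invariant, and $|\im\Xi|\le2$. Fix $L\geq2$, and put $\chi_a=\exp(-(\Xi-a)^2/L^2)$ for $a\in\R$. Multiplication by $\chi_a$ preserves $K_c$, so $P_c\bar\chi_a=P_c\bar\chi_aP_c$ on invariant forms. Consequently
\[
\|P_c\sigma\chi_af_c\|\le\|\chi_aP_c\sigma f_c\|+2\|(\im\chi_a)f_c\| .
\]
Here $|\chi_a|$ is comparable to $e^{-(u-a)^2/L^2}$, and $|\im\chi_a|\le4L^{-2}|u-a|\,|\chi_a|$. Once $\|P_c\sigma f_c\|\le1/L$, integration in $a$ gives
\[
\int_\R\Big(L^2\|P_c\sigma\chi_af_c\|^2+L^{-2}\|(u-a)\chi_af_c\|^2\Big)\,da\le CL\le C'\int_\R\|\chi_af_c\|^2\,da .
\]
Choose $a$ at which the inequality between the outer integrands holds, normalize $\chi_af_c$, and put $u_c=\max(a,0)$. Since $u>0$, we obtain new unit vectors $f_c\in K_c$ with
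\begin{equation}\label{local}
\|P_c\sigma f_c\|\le C/L,\qquad\|(u-u_c)f_c\|\le CL ,
\end{equation}
where $C$ is independent of $L$. In particular, the sequence is tight.

Pass to a subsequence along which $u_c\to u_*$ and $f_c$ converges weakly to some $f$. By Lemma \ref{limit}(a), $f\in K$. By Lemma \ref{limit}(c), we can write $f_c=f_c'+f_c''$ with both terms in $K_c$ and $f_c'\to f$ strongly. Then $f_c''$ is tight and tends weakly to zero. Lemma \ref{limit}(c),(d) and Lemma \ref{model} now give
\[
\|P_c\sigma f_c\|^2=\|P\sigma f\|^2+\|f_c''\|^2+o(1)\geq c_0^2\big(\|f\|^2+\|f_c''\|^2\big)+o(1)=c_0^2+o(1).
\]
For $L$ large, this contradicts \eqref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (ii)]
Let $\varepsilon_c=\beta/c$, and set
\[
\sigma_c=z^{\varepsilon_c}\big/\,\overline{z^{\varepsilon_c}}=\sigma e^{2i\beta\theta/c}.
\]
Then $|\sigma_c-\sigma|\le\pi\beta/c$. By Proposition \ref{toeplitz}, we can fix $c$ so large that $\varepsilon_c<\min(\varepsilon,1/2)$, the operator $P_c\sigma_c$ on $K_c$ is bounded below by $c_1/2$, and its adjoint $P_c\bar\sigma_c$ is not bounded below by $c_1/2$. The operator then has closed range, but it cannot be invertible. So there is a nonzero $G\in K_c$ with
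\begin{equation}\label{orth}
(\sigma_cf',G)=0
\end{equation}
for all $f'\in K_c$. Averaging over the rotations extends \eqref{orth} to all $\db$-closed $f'\in L^2_{(0,1)}(\Omega_c)$.

Choose a smooth compactly supported form $f$ with $(f,z^{-\varepsilon_c}G)\neq0$. Suppose that $z^{-\varepsilon_c}P_1f\in L^2$. For $\nu>0$, the holomorphic function $z^{-\varepsilon_c}e^{-\nu(\log z)^2}$ is bounded. Its product with $G$ is therefore closed and square integrable, so
\[
\big(f,z^{-\varepsilon_c}e^{-\nu(\log z)^2}G\big)=\big(P_1f,z^{-\varepsilon_c}e^{-\nu(\log z)^2}G\big).
\]
The factors $e^{-\nu(\log z)^2}$ stay uniformly bounded as $\nu\to0$. By dominated convergence and \eqref{orth},
\[
(f,z^{-\varepsilon_c}G)=\big(\sigma_c\,z^{-\varepsilon_c}P_1f,\,G\big)=0 ,
\]
a contradiction. Thus $|z|^{-\varepsilon_c}P_1f\notin L^2$.

Since $\Omega_c$ does not meet $\{z=0\}$, we have $\delta\le|z|$. For $\varepsilon_c<1/2$, multiplication by $\delta^{-\varepsilon_c}$ maps $W^{\varepsilon_c}$ into $L^2$ (\cite{LM}, Chapter 1, Theorem 11.2). Hence $P_1f\notin W^{\varepsilon_c}$, and a fortiori $P_1f\notin W^\varepsilon$. Part (i) holds for every $c\geq 10$, so the proof of Theorem \ref{main} is complete.
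\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} D. E. Barrett, \emph{Behavior of the Bergman projection on the Diederich--Forn\ae ss worm}, Acta Math. \textbf{168} (1992), 1--10.

\bibitem{BSa} D. E. Barrett and S. \c{S}ahuto\u{g}lu, \emph{Irregularity of the Bergman projection on worm domains in $\C^n$}, Michigan Math. J. \textbf{61} (2012), 187--198.

\bibitem{BL} S. Bell and E. Ligocka, \emph{A simplification and extension of Fefferman's theorem on biholomorphic mappings}, Invent. Math. \textbf{57} (1980), 283--289.

\bibitem{BS90} H. P. Boas and E. J. Straube, \emph{Equivalence of regularity for the Bergman projection and the $\db$-Neumann operator}, Manuscripta Math. \textbf{67} (1990), 25--33.

\bibitem{BS91} H. P. Boas and E. J. Straube, \emph{Sobolev estimates for the $\db$-Neumann operator on domains in $\C^n$ admitting a defining function that is plurisubharmonic on the boundary}, Math. Z. \textbf{206} (1991), 81--88.

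\bibitem{BS99} H. P. Boas and E. J. Straube, \emph{Global regularity of the $\db$-Neumann problem: a survey of the $L^2$-Sobolev theory}, Several Complex Variables, MSRI Publ. \textbf{37}, Cambridge Univ. Press, 1999, 79--111.

\bibitem{CS} M. \c{C}elik and E. J. Straube, \emph{Observations regarding compactness in the $\db$-Neumann problem}, Complex Var. Elliptic Equ. \textbf{54} (2009), 173--186.

\bibitem{Ch} M. Christ, \emph{Global $C^\infty$ irregularity of the $\db$-Neumann problem for worm domains}, J. Amer. Math. Soc. \textbf{9} (1996), 1171--1185.

\bibitem{CF} M. Christ and S. Fu, \emph{Compactness in the $\db$-Neumann problem, magnetic Schr\"odinger operators, and the Aharonov--Bohm effect}, Adv. Math. \textbf{197} (2005), 1--40.

\bibitem{DF} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

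\bibitem{FK} G. B. Folland and J. J. Kohn, \emph{The Neumann Problem for the Cauchy--Riemann Complex}, Princeton Univ. Press, 1972.

\bibitem{HM} A.-K. Herbig and J. D. McNeal, \emph{Regularity of the Bergman projection on forms and plurisubharmonicity conditions}, Math. Ann. \textbf{336} (2006), 335--359.

\bibitem{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem{Ki} C. O. Kiselman, \emph{A study of the Bergman projection in certain Hartogs domains}, Proc. Sympos. Pure Math. \textbf{52}, Part 3, Amer. Math. Soc., 1991, 219--231.

\bibitem{Ko} J. J. Kohn, \emph{Global regularity for $\db$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

\bibitem{KN} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.

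\bibitem{KS} K. Kuwae and T. Shioya, \emph{Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry}, Comm. Anal. Geom. \textbf{11} (2003), 599--673.

\bibitem{LM} J.-L. Lions and E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications, Vol. I}, Springer, 1972.

\bibitem{St} E. J. Straube, \emph{Lectures on the $\mathcal L^2$-Sobolev Theory of the $\db$-Neumann Problem}, ESI Lectures in Mathematics and Physics, European Math. Soc., 2010.

\bibitem{WYZ} Q. Wang, Y. Yuan, and X. Zhang, \emph{Analytic discs and compactness of the $\db$-Neumann operator}, preprint, 2026, arXiv:2609.01561.

\end{thebibliography}

\end{document}
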